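\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\M}{\mathrm{M}}
\newcommand{\Fbar}{\overline{F}}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Ld}{Ld}
\DeclareMathOperator{\lann}{lann}
\DeclareMathOperator{\Span}{span}

\title{Prime Ideals in Algebras of Quadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finitely generated algebra over a field, and suppose that its growth
function is at most $ck^2+o(k^2)$. We prove that $A$ has at most $2c$ prime ideals
whose quotient has Gelfand--Kirillov dimension larger than $1$, and that the
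classical Krull dimension of $A$ is at most $2c+1$. This answers a question going
back to Bergman, which Bell and Smoktunowicz had settled for graded algebras.
The result rests on a sharp version of Bergman's gap theorem for ideals of prime
algebras. Its proof resembles the row-by-row enlargement of matrix corners, used
by Blumenthal and First to bound irredundant generating sets, but applies to algebras that
contain no matrix units. The same method shows that no domain has lower
transcendence degree strictly between $1$ and $2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $F$ and an affine (i.e., finitely generated) $F$-algebra $A$.
A \emph{frame} of $A$ is a finite-dimensional subspace $S$ which contains $1$ and
generates $A$. The \emph{Gelfand--Kirillov dimension} of $A$ is
$\GK A=\limsup_k \log_k \dim S^k$, and $A$ has \emph{quadratic growth} if
$\dim S^k$ lies between two positive multiples of $k^2$.
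Affine algebras with $\GK A\leq 1$ satisfy a polynomial identity \cite{SSW}, and
Bergman's gap theorem excludes $1<\GK A<2$ \cite[Thm.~2.5]{KL}. Quadratic growth is
thus the slowest growth at which polynomial identities can fail. Our first result
says that it still restricts the prime spectrum severely.

\begin{thm}\label{TH:primes}
Let $A$ be an affine $F$-algebra with frame $S$, and suppose that
$c:=\liminf_k k^{-2}\dim S^k$ is finite. Then:
\begin{enumerate}[label=(\roman*)]
\item $A$ has at most $2c$ prime ideals $P$ with $\GK A/P>1$;
\item $A$ has at most $2c$ primitive ideals of infinite codimension;
\item the classical Krull dimension of $A$ is at most $2c+1$. In particular, $A$
satisfies the ascending and descending chain conditions on prime ideals.
\end{enumerate}
\end{thm}

For $A=F[x,y]$ and $S=\Span\{1,x,y\}$ we have $c=\frac12$, so equality holds in (i)
and (iii). The direct product of $r$ copies of $F[x,y]$, framed by $r$ copies of
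$S$, shows that (i) is sharp whenever $2c=r$ is a positive integer.

Whether an algebra of quadratic growth can have infinite classical Krull dimension
is a question usually attributed to Bergman. Bell and Smoktunowicz \cite{BS08}
showed that this does not happen for graded algebras. They also proved that in a
prime graded algebra of quadratic growth, the nonzero primes $P$ with $\GK A/P=2$
have nonzero intersection, and they obtained stronger finiteness statements for
monomial algebras. To our knowledge, the question has remained open without a
grading. One cannot simply pass to the associated graded algebra, since distinct
primes of $A$ may give rise to graded ideals that are not prime and have the same
radical.

\medskip

Theorem~\ref{TH:primes} is a consequence of our second result, a lower bound on the
growth of ideals.

\begin{thm}\label{TH:corner}
Let $A$ be a prime affine $F$-algebra with $\GK A>1$, let $S$ be a frame of $A$,
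and let $0\neq g\in A$. Then
\begin{equation}\label{EQ:main}
\dim (US+S^kg)\geq \dim U+k+1
\end{equation}
for every finite-dimensional subspace $U\subseteq A$ and every $k\geq 0$.
Consequently, for all $i,j,k\geq 0$,
\begin{equation}\label{EQ:corner}
\dim S^igS^j\geq (i+1)(j+1)
\qquad\text{and}\qquad
\dim \sum_{i+j=k}S^igS^j\geq \binom{k+2}{2}.
\end{equation}
\end{thm}

Both bounds in \eqref{EQ:corner} are attained, see Example~\ref{EX:Toeplitz}.
For $g=1$, the second one is Bergman's gap theorem for prime algebras. Quadratic
lower bounds for ideals were obtained by Bell and Smoktunowicz under extra
hypotheses, namely, the presence of a grading \cite{BS08} or the absence of local
nilpotence \cite{BS10}. Theorem~\ref{TH:corner} needs neither, and its leading
coefficient $\frac12$ does not depend on $A$, $S$ or $g$. This uniformity is what
allows us to count prime ideals.

The proof resembles an argument in the work of Blumenthal and First \cite{BF} on
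irredundant generating sets for $\M_n(F)$. They start with a corner
$\M_{p\times q}(F)$ of $\M_n(F)$ and observe that either the generators share a
block triangular form, which is impossible, or one of them adds a row or a column
to the corner \cite[Lems.~3.4, 3.5]{BF}. If $g$ is a rank-one element of an
irreducible algebra of infinite matrices, then the same reasoning exhibits an
$(i+1)\times(j+1)$ corner inside $S^igS^j$.

A general prime algebra has no rank-one elements, and hence no visible rows. We
therefore attach to every finite-dimensional subspace $X\subseteq A$ the integer
\[
\rho(X)=\min_U\,\bigl(\dim(US+X)-\dim U\bigr)
\]
and use it in place of the number of rows that $X$ meets. A dichotomy similar to that of
\cite{BF} holds: either multiplication by $S$ adds a row to $S^kg$ for every
$k$, or the left ideal $Ag$ meets only finitely many rows. In the second case, we
embed $A$ in a matrix algebra over a rational function field, which forces linear
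growth.

The definition of $\rho$ is modelled on the description of the noncommutative rank
of a matrix space by shrunk subspaces \cite{FR}. The way we exploit its
submodularity descends from Hamidoune's isoperimetric method \cite{Ha} and its linear
versions, e.g., \cite{BSZ}.

\medskip

The function $\rho$ has two other uses. First, it shows that the PI degree of a
prime affine algebra of Gelfand--Kirillov dimension $1$ is at most
$\liminf_k(\dim S^k-\dim S^{k-1})$, which is optimal (Corollary~\ref{CR:PI}).
Earlier bounds, valid more generally for semiprime algebras, were derived from
estimates on the length of matrix algebras \cite{PSW}, \cite{Sh}. Second, it yields
an isoperimetric inequality for domains.

\begin{thm}\label{TH:iso}
Let $A$ be an affine domain over $F$ with $\GK A>1$, let $S$ be a frame of $A$, and
let $M$ be a torsion-free right $A$-module. If $U\subseteq M$ is a
finite-dimensional subspace and $\delta=\dim US-\dim U$, then
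\[
\dim U\leq \delta(\delta-1).
\]
\end{thm}

For $A=M=F[x,y]$ and $U=S^k$ we have $\dim U=\frac12\delta(\delta-1)$, so the bound
is within a factor of $2$ of the best possible. Inequalities of this kind define
Zhang's \emph{lower transcendence degree} $\Ld$ \cite{Zh}; see also \cite{DA} and
\cite{Be}. Theorem~\ref{TH:iso} gives the analogue of Bergman's gap for this
invariant, for which we know of no earlier proof.

\begin{cor}\label{CR:Ld}
Let $A$ be a domain over $F$, not necessarily affine. If $\GK A>1$, then
$\Ld A\geq 2$, and otherwise $\Ld A\leq 1$. In particular, no domain has lower
transcendence degree strictly between $1$ and $2$.
\end{cor}

Here is an outline of what follows. Section~\ref{sec:prelim} fixes notation and
collects a few standard facts. The function $\rho$ is studied in
Section~\ref{sec:rows}. We prove Theorem~\ref{TH:corner} in
Section~\ref{sec:corner} and deduce Theorem~\ref{TH:primes} in
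Section~\ref{sec:primes}. Section~\ref{sec:Ld} deals with domains.

\section{Conventions and Preliminaries}\label{sec:prelim}

The ground field $F$ is arbitrary unless we say otherwise, and $\Fbar$ is an
algebraic closure of it. All algebras are associative with $1$. The product $XY$ of
two subspaces is the span of the products of their elements, and $S^0=F$. For a
subset $Y$ of an algebra $A$, we put $\lann(Y)=\{a\in A: aY=0\}$. A right module $M$
over a domain is \emph{torsion-free} if $ua=0$ implies $u=0$ or $a=0$. We say that
$A$ has \emph{at most linear growth} if $\dim S^k=O(k)$ for a frame $S$.

\begin{prp}\label{PR:faithful}
A prime algebra $A$ acts faithfully on each of its nonzero one-sided ideals. Hence,
if one of these ideals is finite-dimensional, then so is $A$.
\end{prp}

\begin{proof}
If $h\neq 0$ and $aAh=0$ or $hAa=0$, then $a=0$ by primeness.
\end{proof}

\begin{prp}\label{PR:linear}
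Every affine $F$-subalgebra of $\M_N(\Fbar(t))$ has at most linear growth.
\end{prp}

\begin{proof}
Let $S$ be a frame. There are a finite extension $F'$ of $F$, a nonzero $q\in F'[t]$
and an integer $d$ such that the entries of all matrices in $qS$ are polynomials over
$F'$ of degree at most $d$. The entries of matrices in $q^kS^k$ then have degree at
most $dk$, so $\dim S^k\leq [F':F]N^2(dk+1)$.
\end{proof}

\begin{prp}\label{PR:closure}
Every prime $F$-algebra $A$ is an $F$-subalgebra of a prime $\Fbar$-algebra $A'$
with $A'=\Fbar A$.
\end{prp}

\begin{proof}
By Zorn's lemma, $A\otimes_F\Fbar$ has an ideal $Q$ which is maximal subject to
$Q\cap A=0$. Two ideals properly containing $Q$ meet $A$ in nonzero ideals, whose
product is nonzero and so is not contained in $Q$. Thus $Q$ is prime, and we take
$A'=(A\otimes_F\Fbar)/Q$.
\end{proof}

We shall also use the following theorem.

\begin{thm}[{Small--Warfield \cite{SW}}]\label{TH:SW}
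A prime affine algebra of Gelfand--Kirillov dimension $1$ is a finitely generated
module over its center.
\end{thm}

\begin{cor}\label{CR:SW}
Let $B$ be a prime affine algebra with $\GK B\leq 1$. Then every nonzero ideal and
every primitive ideal of $B$ has finite codimension.
\end{cor}

\begin{proof}
We may assume that $B$ is infinite-dimensional, so that $\GK B=1$. By
Theorem~\ref{TH:SW} and the Artin--Tate lemma, the center $Z$ of $B$ is an affine
commutative domain of Krull dimension $1$. A nonzero ideal of the prime PI ring $B$
contains a nonzero $z\in Z$, and $B/zB$ is a finitely generated module over the
finite-dimensional algebra $Z/zZ$. A primitive ideal of $B$ meets $Z$ in a maximal
ideal, so it is nonzero.
\end{proof}

\section{Counting Rows}\label{sec:rows}

In this section, $A$ is an affine $F$-algebra with a fixed frame $S$. For a
finite-dimensional subspace $X\subseteq A$, define
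\[
\rho(X)=\min_U\,\bigl(\dim(US+X)-\dim U\bigr),
\]
where $U$ ranges over the finite-dimensional subspaces of $A$. Since
$U\subseteq US$, this is a nonnegative integer. It is monotone in $X$, and taking
$U=0$ gives $\rho(X)\leq\dim X$. For an arbitrary subspace $X$, we let $\rho(X)$ be
the supremum of $\rho$ over the finite-dimensional subspaces of $X$.

\begin{example}\label{EX:Toeplitz}
Let $A=F\langle x,y\rangle/(yx-1)$, $S=\Span\{1,x,y\}$ and $g=1-xy$. This algebra is
prime and has quadratic growth. We have $yg=gx=0$, and the elements
$e_{ij}=x^igy^j$ ($i,j\geq 0$) are matrix units. The space $S^igS^j$ is exactly the
upper left $(i+1)\times(j+1)$ corner, so equality holds in both parts of
\eqref{EQ:corner}.

If $U=\Span\{e_{00},\dots,e_{0j}\}$, then $US=U+Fe_{0,j+1}$. Hence the entire row
$gA$ satisfies $\rho(gA)\leq 1$. On the other hand, Theorem~\ref{TH:corner} says that
the column $S^kg=\Span\{e_{00},\dots,e_{k0}\}$ has $\rho(S^kg)=k+1$.
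\end{example}

\begin{lem}\label{LM:positive}
If $A$ is prime and infinite-dimensional, then $\rho(X)\geq 1$ for every nonzero
subspace $X$.
\end{lem}

\begin{proof}
We may assume that $\dim X<\infty$. If $\rho(X)=0$, then $US+X=U$ for some
finite-dimensional $U$. Such a $U$ is a nonzero right ideal, contrary to
Proposition~\ref{PR:faithful}.
\end{proof}

Everything else that we need about $\rho$ follows from one inequality.

\begin{lem}\label{LM:submodular}
Let $X\subseteq Y$ and $Z$ be finite-dimensional subspaces of $A$, and let $a\in A$.
Then
\[
\rho(Z+aY)-\rho(Z+aX)\leq \rho(Y)-\rho(X).
\]
\end{lem}

\begin{proof}
Choose $U$ and $W$ attaining the minima that define $\rho(Y)$ and $\rho(Z+aX)$,
respectively. Put
\[
U'=US+Y,\quad W'=WS+Z+aX,\quad U_0=\{u\in U: au\in W\},\quad U_0'=U_0S+X.
\]
Then $U_0'\subseteq U'$ and $aU_0'\subseteq W'$. Left multiplication by $a$ therefore
induces an isomorphism $U/U_0\to (W+aU)/W$ and a surjection
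$U'/U_0'\to (W'+aU')/W'$. Since $(W+aU)S+Z+aY=W'+aU'$, we get
\begin{align*}
\rho(Z+aY)&\leq \dim(W'+aU')-\dim(W+aU)\\
&\leq (\dim W'-\dim W)+(\dim U'-\dim U)-(\dim U_0'-\dim U_0)\\
&\leq \rho(Z+aX)+\rho(Y)-\rho(X).\qedhere
\end{align*}
\end{proof}

The next lemma plays the role of \cite[Lem.~3.5]{BF}: if no generator adds a row at
some step, then no row is ever added again.

\begin{lem}\label{LM:row-inc}
Let $g\in A$ and $k\geq 0$. If $\rho(S^{k+1}g)=\rho(S^kg)$, then
$\rho(Ag)=\rho(S^kg)$.
\end{lem}

\begin{proof}
It suffices to show that $\rho(S^{k+2}g)=\rho(S^{k+1}g)$ and to iterate. Put $X=S^kg$
and $Y=S^{k+1}g$, let $a_1,\dots,a_m$ be a basis of $S$, and set
\[
Z_i=Y+a_1Y+\dots+a_iY\qquad(0\leq i\leq m).
\]
Then $Z_0=S^{k+1}g$ and $Z_m=S^{k+2}g$. As $a_iX\subseteq Y\subseteq Z_{i-1}$,
Lemma~\ref{LM:submodular} gives
\[
\rho(Z_i)-\rho(Z_{i-1})=\rho(Z_{i-1}+a_iY)-\rho(Z_{i-1}+a_iX)
\leq\rho(Y)-\rho(X)=0.\qedhere
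\]
\end{proof}

Together with Lemma~\ref{LM:positive}, this gives:

\begin{cor}\label{CR:dichotomy}
Suppose that $A$ is prime and infinite-dimensional, and let $0\neq g\in A$. Then
either $\rho(S^kg)\geq k+1$ for all $k\geq 0$, or $\rho(Ag)<\infty$.
\end{cor}

\section{Corners in Prime Algebras; Proof of Theorem~\ref{TH:corner}}
\label{sec:corner}

We keep the notation of Section~\ref{sec:rows}. Our task is to understand the second
alternative of Corollary~\ref{CR:dichotomy}.

\begin{thm}\label{TH:finite-rows}
Suppose that $A$ is prime and $\rho(Ag)<\infty$ for some nonzero $g\in A$. Then $A$
is isomorphic to an $F$-subalgebra of $\M_N(\Fbar(t))$ for some $N$. In particular,
$A$ has at most linear growth.
\end{thm}

The proof needs three lemmas. In all of them, we assume that $A$ is prime and
infinite-dimensional, that $g\neq 0$, and that $\delta:=\rho(Ag)$ is finite.

\begin{lem}\label{LM:chains}
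If $Y_0,\dots,Y_r$ are subsets of $A$ with
$\lann(Y_0)\supsetneq\dots\supsetneq\lann(Y_r)$, then $r\leq\delta$.
\end{lem}

\begin{proof}
For $1\leq i\leq r$, choose $a_i\in\lann(Y_{i-1})$ and $y_i\in Y_i$ with
$a_iy_i\neq0$. By primeness, there is $u_i\in y_iAg$ with $a_iu_i\neq 0$. If $j<i$,
then $a_i\in\lann(Y_j)$, so $a_iu_j=0$. Put $X_i=\Span\{u_1,\dots,u_i\}\subseteq Ag$.
Lemmas~\ref{LM:submodular} and~\ref{LM:positive} give
\[
\rho(X_i)-\rho(X_{i-1})\geq\rho(a_iX_i)-\rho(a_iX_{i-1})=\rho(Fa_iu_i)\geq 1.
\]
Summing over $i$, we find that $r\leq\rho(X_r)\leq\delta$.
\end{proof}

For $z\in Ah$, right multiplication by $z$ maps the left ideal $Ah$ to itself. We
write $(Ah)_z$ for $Ah$ regarded as an $F[t]$-module in which $t$ acts in this way.
The next argument is a variant of the classical choice of an element of minimal rank.

\begin{lem}\label{LM:torsion-free}
If $F$ is algebraically closed, then there are $0\neq h\in AgA$ and $z\in Ah$ such
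that $(Ah)_z$ is torsion-free.
\end{lem}

\begin{proof}
By Lemma~\ref{LM:chains}, we can choose $0\neq h\in AgA$ such that $\lann(h)$ is
maximal among the left annihilators of nonzero elements of $AgA$.

\emph{Claim. $hAh\nsubseteq Fh$.}
Suppose otherwise, and let $v_1,\dots,v_r\in Ah$ be linearly independent. Every
$a\in hA$ defines a linear functional $\phi_a$ on $Ah$ by $av=\phi_a(v)h$. By
primeness, these functionals have no common nonzero root. Hence there are
$a_1,\dots,a_r\in hA$ with $a_iv_i=h$ and $a_iv_j=0$ for $j\neq i$. The ideals
$\lann(\{v_1,\dots,v_i\})$, $0\leq i\leq r$, thus decrease strictly, and
$r\leq\delta$ by Lemma~\ref{LM:chains}. This means that $Ah$ is finite-dimensional,
contrary to Proposition~\ref{PR:faithful}. The claim is proved.

Choose $y\in A$ with $hyh\notin Fh$ and put $z=yh$. For every $\lambda\in F$, the
element $h(z-\lambda)$ is a nonzero member of $AgA$ whose left annihilator contains
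$\lann(h)$. By maximality, the two annihilators coincide. In other words, right
multiplication by $z-\lambda$ is injective on $Ah$. Since every nonzero polynomial
over $F$ splits into linear factors, $(Ah)_z$ is torsion-free.
\end{proof}

\begin{lem}\label{LM:finite-rank}
For all $h\in AgA$ and $z\in Ah$, the $F[t]$-module $(Ah)_z$ has finite rank.
\end{lem}

\begin{proof}
Choose $d$ such that $h\in AgS^d$ and $z\in S^d$, and put $N=\delta\dim S^{2d}$.
Let $u_1,\dots,u_r\in Ah$ be linearly independent over $F[t]$. We show that
$r\leq N$.

There is a finite-dimensional subspace $Y\subseteq Ag$ with $u_1,\dots,u_r\in YS^d$.
Since $\rho(Y)\leq\delta$, there are finite-dimensional subspaces $U$ and $C$ such
that
\[
U':=US+Y=U+C\qquad\text{and}\qquad\dim C\leq\delta.
\]
Then $U'S\subseteq U'+CS$, and by induction $U'S^j\subseteq U'+CS^j$ for all $j$.
Put $W=U'S^d$ and $C'=CS^{2d}$. The space $W$ contains $U'$ and $u_1,\dots,u_r$, we
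have $\dim C'\leq N$, and
\[
Wz\subseteq U'S^{2d}\subseteq W+C'.
\]
Another induction gives, for every $k\geq 1$,
\[
W+Wz+\dots+Wz^k\subseteq W+C'+C'z+\dots+C'z^{k-1}.
\]
The left-hand side contains the $r(k+1)$ linearly independent elements $u_iz^j$
($0\leq j\leq k$), while the right-hand side has dimension at most $\dim W+kN$.
Letting $k\to\infty$, we get $r\leq N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:finite-rows}]
The last assertion follows from the first by Proposition~\ref{PR:linear}. We prove
the first in two cases.

\emph{Case I. $F$ is algebraically closed.}
If $\dim A<\infty$, then the regular representation is an embedding of the required
kind. Otherwise, take $h$ and $z$ as in Lemma~\ref{LM:torsion-free}. The left action
of $A$ on $Ah$ is faithful (Proposition~\ref{PR:faithful}) and commutes with right
multiplication by $z$. Since $(Ah)_z$ is torsion-free, $A$ acts faithfully on the
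$F(t)$-vector space $(Ah)_z\otimes_{F[t]}F(t)$. This space is finite-dimensional by
Lemma~\ref{LM:finite-rank}.

\emph{Case II. $F$ is arbitrary.}
Let $A'$ be as in Proposition~\ref{PR:closure}, and let $\rho'$ be the function
attached to the $\Fbar$-algebra $A'$ and its frame $\Fbar S$. For finite-dimensional
$U,X\subseteq A$, the space $\Fbar(US+X)/\Fbar U$ is a quotient of
$((US+X)/U)\otimes_F\Fbar$. Hence
\begin{equation}\label{EQ:base-change}
\rho'(\Fbar X)\leq\rho(X).
\end{equation}
Passing to suprema, we see that \eqref{EQ:base-change} holds for all subspaces $X$.
In particular $\rho'(A'g)<\infty$, and Case~I embeds $A'$, hence also $A$, in some
$\M_N(\Fbar(t))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:corner}]
Since $\GK A>1$, the algebra $A$ is infinite-dimensional, and $\rho(Ag)=\infty$ by
Theorem~\ref{TH:finite-rows}. Corollary~\ref{CR:dichotomy} now says that
$\rho(S^kg)\geq k+1$ for all $k$, which is \eqref{EQ:main}.

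Taking $U=0$ in \eqref{EQ:main} gives $\dim S^ig\geq i+1$. Taking $U=S^igS^{j-1}$ and
$k=i$ gives
\[
\dim S^igS^j\geq\dim S^igS^{j-1}+i+1\qquad(j\geq 1).
\]
This proves the first part of \eqref{EQ:corner}. For the second, put
$B_k=\sum_{i+j=k}S^igS^j$ and $B_{-1}=0$. Then $B_k=B_{k-1}S+S^kg$, so
$\dim B_k\geq\dim B_{k-1}+k+1$ for all $k\geq 0$.
\end{proof}

\begin{remark}\label{RM:gap}
Let $A$ be a prime affine algebra with $\GK A<2$. Then $\rho(A)<\infty$. This is
clear if $\dim A<\infty$. Otherwise, the first alternative of
Corollary~\ref{CR:dichotomy} with $g=1$ would give $\dim S^k\geq\binom{k+2}{2}$, as in
the last proof. By Theorem~\ref{TH:finite-rows}, $A$ therefore has at most linear
growth and satisfies a polynomial identity. For prime algebras, this recovers
Bergman's gap theorem and the main result of \cite{SSW} without any combinatorics on
words.
\end{remark}

\begin{cor}\label{CR:PI}
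Let $A$ be a prime affine algebra with frame $S$ and $\GK A=1$. Then $A$ embeds in
$\M_r(K)$ for some field $K\supseteq F$ and some
\[
r\leq\liminf_k\,(\dim S^k-\dim S^{k-1}).
\]
\end{cor}

\begin{proof}
Taking $U=S^{k-1}$ in the definition of $\rho$ shows that
$\rho(S^j)\leq\dim S^k-\dim S^{k-1}$ whenever $k\geq\max\{j,1\}$. It is thus enough
to find an embedding with $r\leq\rho(A)$.

Let $A'$ and $\rho'$ be as in Case~II above. By Remark~\ref{RM:gap} and
\eqref{EQ:base-change}, we have $\rho'(A')\leq\rho(A)<\infty$, so $A'$ is a prime PI
algebra of at most linear growth over $\Fbar$. It is infinite-dimensional over
$\Fbar$, because an affine $F$-subalgebra of a finite-dimensional $\Fbar$-algebra is
finite-dimensional over $F$.

Let $Z$ be the center of $A'$ and let $K$ be its fraction field. By Posner's theorem
\cite[\S1.7]{Ro}, $A'\otimes_ZK$ is a finite-dimensional central simple $K$-algebra.
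The growth of $A'$ forces $K$ to have transcendence degree at most $1$ over $\Fbar$.
By Tsen's theorem \cite[\S6.2]{GS}, such a field has trivial Brauer group, so
$A'\otimes_ZK\cong\M_r(K)$ for some $r$. Choose $0\neq z\in Z$ with $ze_{ii}\in A'$
for all $i$. The left annihilators in $A'$ of the sets $\{ze_{11},\dots,ze_{ii}\}$,
$0\leq i\leq r$, decrease strictly. Hence $r\leq\rho'(A')$ by Lemma~\ref{LM:chains}.
\end{proof}

The bound is attained by the path algebra of an oriented cycle with $r$ vertices,
framed by the paths of length at most $1$. Its PI degree is $r$, and it has exactly
$r$ paths of each length.

\section{The Prime Spectrum; Proof of Theorem~\ref{TH:primes}}\label{sec:primes}

We first show that each prime ideal with a large quotient contributes its own copy of
$k^2/2$ to the growth.

\begin{prp}\label{PR:count}
Let $A$ be an affine algebra with frame $S$, and let $P_1,\dots,P_r$ be distinct prime
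ideals with $\GK A/P_i>1$ for all $i$. Then there is $d\geq 0$ such that
\[
\dim S^k\geq r\binom{k-d+2}{2}\qquad\text{for all }k\geq d.
\]
\end{prp}

\begin{proof}
Number the primes so that $P_j\nsubseteq P_i$ whenever $j<i$; for this, list a maximal
one first and continue in the same way with the rest. Put $I_0=A$ and
$I_i=P_1\cap\dots\cap P_i$. Since $P_i$ is prime and contains none of
$P_1,\dots,P_{i-1}$, there is $g_i\in I_{i-1}$ with $g_i\notin P_i$. Choose $d$ with
$g_1,\dots,g_r\in S^d$.

Let $k\geq d$. The space $S^k\cap I_{i-1}$ contains $\sum_{p+q=k-d}S^pg_iS^q$. By
Theorem~\ref{TH:corner}, applied to $A/P_i$ and the images of $S$ and $g_i$, its image
in $A/P_i$ has dimension at least $\binom{k-d+2}{2}$. The kernel of
$S^k\cap I_{i-1}\to A/P_i$ is $S^k\cap I_i$, so
\[
\dim(S^k\cap I_{i-1})-\dim(S^k\cap I_i)\geq\binom{k-d+2}{2}.
\]
Now sum over $i=1,\dots,r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:primes}]
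(i) If there are $r$ such primes, then Proposition~\ref{PR:count} gives $c\geq r/2$.

(ii) A primitive ideal $P$ is prime, and if $\GK A/P\leq 1$, then $P$ has finite
codimension by Corollary~\ref{CR:SW}. The assertion thus follows from (i).

(iii) Consider a chain of prime ideals. By (i), at most $2c$ of its members $P$ satisfy
$\GK A/P>1$. Suppose that it has members $P\subsetneq P'$ with $\GK A/P\leq 1$. By
Corollary~\ref{CR:SW}, $A/P'$ is a finite-dimensional prime algebra, so it is simple and
$P'$ is maximal. The chain therefore has at most two members with $\GK A/P\leq 1$, and
its length is at most $2c+1$.
\end{proof}

\begin{remark}
If $A$ in Theorem~\ref{TH:primes} is prime, then (i) shows that the nonzero primes $P$
with $\GK A/P>1$ have nonzero intersection. This removes the grading from the
corresponding theorem of \cite{BS08}. Our method says nothing about the number of primes
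with $\GK A/P=1$. There are infinitely many of them in $F[x,y]$, and we do not know
whether there can be infinitely many in a prime algebra of quadratic growth that
satisfies no polynomial identity.
\end{remark}

\section{An Application to Lower Transcendence Degree}\label{sec:Ld}

We now turn to Theorem~\ref{TH:iso}. A subspace $U$ with small boundary need not contain
a translate of a large ball $S^k$, but it does contain a translate of any sufficiently
short path. We will show that along a generic path, every step adds a row.

\begin{lem}\label{LM:translate}
Let $A$ be an affine domain with frame $S$, let $M$ be a torsion-free right $A$-module,
and let $0\neq u\in M$. For finite-dimensional subspaces $X\subseteq A$ and
$U\subseteq M$, we have
\[
\rho(X)\leq\dim(US+uX)-\dim U.
\]
In particular, $\rho(aX)=\rho(X)$ for every nonzero $a\in A$.
\end{lem}

\begin{proof}
Put $U_0=\{b\in A: ub\in U\}$. As $b\mapsto ub$ is injective, $U_0$ is
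finite-dimensional, and this map embeds $(U_0S+X)/U_0$ in $(US+uX)/U$. This proves the
inequality. With $M=A$ and $u=a$, it gives $\rho(X)\leq\rho(aX)$. The reverse inequality
is a special case of Lemma~\ref{LM:submodular}.
\end{proof}

Let $A$, $S$ and $M$ be as in Theorem~\ref{TH:iso}, and let $a_1,\dots,a_m$ be a basis of
$S$. Take indeterminates $t_{ij}$ ($i\geq 1$, $1\leq j\leq m$), let $K$ be the field they
generate over $F$, and denote extension of scalars to $K$ by a subscript. Comparing leading
terms of polynomials in the $t_{ij}$ shows that $A_K$ is a domain and that $M_K$ is a
torsion-free $A_K$-module. Moreover, $A_K$ has the same growth over $K$ as $A$ has over
$F$. Put
\[
x_i=\sum_{j=1}^m t_{ij}a_j\in S_K,\qquad p_0=1,\qquad p_k=x_1x_2\cdots x_k,\qquad
X_k=\Span_K\{p_0,\dots,p_k\}.
\]
From now on, $\rho$ refers to the $K$-algebra $A_K$ and its frame $S_K$.

\begin{prp}\label{PR:path}
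$\rho(X_k)=k+1$ for all $k\geq 0$.
\end{prp}

\begin{proof}
Write $r_k=\rho(X_k)$ and $r_{-1}=0$. A permutation of the indices $i$ induces a semilinear
ring automorphism of $A_K$ which preserves $S_K$, and hence preserves $\rho$. Consequently,
for distinct indices $i_1,\dots,i_k$,
\begin{equation}\label{EQ:symmetry}
\rho\bigl(\Span_K\{1,\ x_{i_1},\ x_{i_1}x_{i_2},\ \dots,\ x_{i_1}\cdots x_{i_k}\}\bigr)=r_k.
\end{equation}

\emph{Claim. $r_{k+1}-r_k\leq r_k-r_{k-1}$ for all $k\geq 0$.}
Put $Y_k=\Span_K\{p_1,\dots,p_k\}$, so that $X_k=K+Y_k$. Every $p_i$ with $i\geq1$ begins
with $x_1$. By Lemma~\ref{LM:translate} and \eqref{EQ:symmetry}, it follows that
$\rho(Y_k)=r_{k-1}$. The claim is now Lemma~\ref{LM:submodular} for $Y_k\subseteq Y_{k+1}$,
$Z=K$ and $a=1$.

We always have $r_k\leq k+1$. Suppose that $r_k\leq k$ for some $k$. Then one of the
nonnegative integers $r_j-r_{j-1}$ with $0\leq j\leq k$ is zero, and the claim shows that
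$r_l=r_k$ for all $l\geq k$.

Fix $l\geq 1$, and let $w=x_{i_1}\cdots x_{i_l}$ with $i_1,\dots,i_l$ distinct and larger
than $k$. By \eqref{EQ:symmetry},
\[
\rho(X_k+Kp_kw)\leq r_{k+l}=\rho(X_k).
\]
By Lemma~\ref{LM:submodular} with $a=1$, adjoining $p_kw$ to any finite-dimensional subspace
containing $X_k$ does not change its value of $\rho$. Any $m$ of the $x_i$ form a basis of
$S_K$. Using $l$ disjoint blocks of $m$ indices, we see that finitely many words $w$ of the
above form span $S_K^l$. Adjoining the corresponding elements $p_kw$ one at a time gives
$\rho(X_k+p_kS_K^l)=r_k$. Hence, by Lemma~\ref{LM:translate},
\[
\rho(S_K^l)=\rho(p_kS_K^l)\leq r_k\qquad\text{for all }l.
\]
This contradicts Theorem~\ref{TH:corner}, which says that $\rho(S_K^l)\geq l+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:iso}]
If $\delta=0$, then $U$ is a finite-dimensional submodule of $M$. As $uA\cong A$ for every
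nonzero $u\in M$, this forces $U=0$. Assume therefore that $\delta\geq 1$, and put
\[
U_j=\{u\in U_K: up_i\in U_K\text{ for }0\leq i\leq j\}.
\]
For $j\geq 1$, the rule $u\mapsto up_j$ defines a linear map $U_{j-1}\to U_KS_K/U_K$ with
kernel $U_j$. Its target has dimension $\delta$, so
\[
\dim_K U_{\delta-1}\geq\dim U-\delta(\delta-1).
\]
It remains to see that $U_{\delta-1}=0$. A nonzero $u\in U_{\delta-1}$ would satisfy
$uX_\delta\subseteq U_KS_K$, so Lemma~\ref{LM:translate} would give
$\rho(X_\delta)\leq\delta$. This is impossible by Proposition~\ref{PR:path}.
\end{proof}

Let $A$ be any domain over $F$. Its Gelfand--Kirillov dimension is the supremum of those of
its affine subalgebras. Following Zhang \cite{Zh}, $\Ld A$ is the supremum of the real numbers
$d\geq 1$ for which there are a finite-dimensional subspace $V\ni 1$ and a constant $c>0$ such
that
\begin{equation}\label{EQ:VDI}
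\dim VW\geq\dim W+c\,(\dim W)^{(d-1)/d}
\end{equation}
for all nonzero finite-dimensional subspaces $W\subseteq A$. If there is no such $d$, then
$\Ld A=0$.

\begin{proof}[Proof of Corollary~\ref{CR:Ld}]
Suppose that $\GK A>1$. Choose an affine subalgebra $B$ with $\GK B>1$ and a frame $V$ of $B$.
Then $A$ is a torsion-free right module over the opposite algebra of $B$. By
Theorem~\ref{TH:iso}, $\dim VW-\dim W\geq(\dim W)^{1/2}$ for all $W$, so $\Ld A\geq 2$.

Now suppose that $\GK A\leq 1$, and let $V\ni 1$ be a finite-dimensional subspace. By
Remark~\ref{RM:gap}, $\dim V^k=O(k)$. Either $V^{k+1}=V^k$ for some $k$, or $\dim V^k\to\infty$
while $\dim V^{k+1}-\dim V^k$ stays bounded along a subsequence. In both cases, the subspaces
$W=V^k$ violate \eqref{EQ:VDI} for every $d>1$ and $c>0$. Hence $\Ld A\leq 1$.
\end{proof}

\begin{remark}
We do not know whether the conclusion of Theorem~\ref{TH:iso} can be improved to
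$\dim U\leq\frac12\delta(\delta-1)$. That would make $F[x,y]$ extremal among all affine domains
of Gelfand--Kirillov dimension larger than $1$.
\end{remark}

\end{document}
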